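\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Kato square root problem on the Sierpi\'nski carpet\\ and other planar fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
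\maketitle

\begin{abstract}
We solve the Kato square root problem on every strongly recurrent metric measure Dirichlet space with two-sided sub-Gaussian heat kernel estimates that is \emph{planar} and has connected annuli. The coefficients are complex, bounded, measurable and accretive. We start from the method of Gao and Yang, in which resistance bounds give pointwise control of harmonic functions. Together with planarity, it produces a harmonic function whose energy measure is \emph{doubling}, and this function takes the place of the Euclidean coordinates. There are three applications. First, the square root estimate holds on the unbounded Sierpi\'nski carpet and on all planar generalized carpets. Second, the \emph{homogeneous} estimate holds on the carpet cable system, on the pre-carpet with Neumann boundary conditions, and on carpet-like manifolds. Third, on all these spaces the square root is a Lipschitz function of the coefficients.
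\end{abstract}

\noindent{\footnotesize\textsl{MSC2020}: 28A80, 31C25, 47B44, 35K08.\\
\textsl{Keywords}: Kato square root problem, harmonic function, resistance, Sierpi\'nski carpet.}

\section{Introduction}

We begin with the square root theorem in Euclidean space. Let $A$ be a bounded measurable function on $\mathbb{R}^d$ with values in the complex $d\times d$ matrices, such that $\re A(x)\xi\cdot\overline{\xi}\ge\lambda|\xi|^2$ for some $\lambda>0$, and let
$$Lf=-\mathrm{div}(A\nabla f).$$
Then the domain of $L^{1/2}$ is $W^{1,2}(\mathbb{R}^d)$, and
\begin{equation}\label{eq_Kato}
\|L^{1/2}f\|_2\asymp\|\nabla f\|_2.
\end{equation}
This is immediate when $A$ is Hermitian. The general problem goes back to Kato \cite{Kat61} and Lions \cite{Lio62}. It was solved for $d=1$ by Coifman, McIntosh, Meyer \cite{CMM82}, and for all $d$ by Auscher, Hofmann, Lacey, McIntosh, Tchamitchian \cite{AHLMT02}.

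The corresponding statement for abstract sectorial forms is false \cite{McI72}, so one has to ask which geometries support it. There are positive answers for Muckenhoupt weights \cite{CR15}, Lie groups \cite{BEM13}, locally uniform domains \cite{BEH20}, and manifolds with lower bounds on the Ricci curvature and the injectivity radius \cite{BM16,AMR22}. See \cite{BR26,Haa26,Nys26} for recent work on degenerate, fractional and kinetic operators. All these proofs draw on Euclidean charts or on a group structure. The metric space framework of \cite{Ban11} requires that Lipschitz functions have bounded gradients.

Our aim is to solve the problem on \emph{infinitely ramified} fractals, of which the Sierpi\'nski carpet is the basic example. We know of no earlier solution on such a space. The unbounded carpet has volume growth $V(x,r)\asymp r^\alpha$ with $\alpha=\log8/\log3$, and its heat kernel has two-sided bounds of the form
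$$\frac{C}{t^{\alpha/\beta}}\exp\left(-c\left(\frac{d(x,y)}{t^{1/\beta}}\right)^{\frac{\beta}{\beta-1}}\right)$$
with $\beta>2$, see \cite{BB92,BB99}. The Euclidean proof compares a function, on each ball, with an affine function, and so reduces (\ref{eq_Kato}) to a Carleson estimate in finitely many directions. On the carpet there is no evident substitute for the affine functions. Energy measures are singular with respect to volume \cite{KM20}, and the harmonic functions on a cell form an infinite dimensional space with no explicit description.

Gao and Yang \cite{GY24} met a similar lack of formulas when proving gradient estimates on the carpet cable system. Their idea was to use strong recurrence, that is, $\beta>\alpha$. In that case a harmonic function can be compared with the equilibrium potential of a \emph{single point}, and this potential is Lipschitz in the resistance metric. They deduced an \emph{upper} bound for the oscillation of harmonic functions on small balls. We show that in the plane the same comparison gives a \emph{lower} bound, provided the function has connected superlevel and sublevel sets. This yields a harmonic function $g$ with doubling energy measure. We then carry out the harmonic analysis with respect to the energy measure of $g$ instead of the volume.

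Here is a special case of the result, which is stated in full in Section \ref{sec_state}. Let $(\cE,\cF)$ be the Dirichlet form of Brownian motion on the unbounded Sierpi\'nski carpet, with energy measure $\Gamma$. Let $a$ be a bounded complex Borel function with $\re a\ge\lambda>0$, and let $L$ be the operator of the form $\int a\dd\Gamma(f,h)$. Then
$$\mathrm{Dom}(L^{1/2})=\cF\quad\text{and}\quad\|L^{1/2}f\|_2^2\asymp\cE(f,f).$$
The proof uses neither self-similarity nor symmetry.

We write $U\lesssim W$ if $U\le CW$, and $U\asymp W$ if also $W\lesssim U$. Constants may depend on the space and on the ellipticity bounds, but not on the coefficients themselves, nor on functions, balls or cubes.

\section{Statement of the main results}\label{sec_state}

In this paper an unbounded metric measure Dirichlet (MMD) space $(X,d,m,\cE,\cF)$ consists of an unbounded geodesic metric space with compact closed balls, a Radon measure of full support, and a strongly local regular Dirichlet form on $L^2(X;m)$. For an open ball $B=B(x,r)$, we put $\sigma B=B(x,\sigma r)$ and $V(x,r)=m(B)$, and $f_B$ is the $m$-average of $f$ over $B$. Functions are complex valued unless they are called real, forms are sesquilinear, and elements of $\cF$ are taken quasi-continuous. We abbreviate $\cE(f)=\cE(f,f)$ and $\Gamma(f)=\Gamma(f,f)$, normalized by $\Gamma(f)(X)=\cE(f)$. For open $U$, let $\cF_U$ be the closure in $\cF$ of the functions with compact support in $U$. The extended and local Dirichlet spaces are $\cF_e$ and $\cF_{\mathrm{loc}}$, see \cite{FOT11}.

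Consider symbols $\varphi\,\partial f$, with $\varphi$ bounded Borel and $f\in\cF$, and the product
$$\langle\varphi\,\partial f,\psi\,\partial h\rangle=\int_X\varphi\overline{\psi}\dd\Gamma(f,h).$$
Completion gives the Hilbert space $\mathcal{H}$ of square integrable one-forms. Bounded Borel functions act on it by multiplication, and $\partial$ obeys the Leibniz rule, see \cite{CS03,HRT13}. On a manifold, $\partial$ is the differential. For $0<\lambda\le\Lambda$, let $\cA(\lambda,\Lambda)$ be the set of operators $A$ on $\mathcal{H}$ that commute with all multiplications and satisfy
$$\|A\|\le\Lambda,\qquad\re\langle A\xi,\xi\rangle\ge\lambda\|\xi\|^2\quad(\xi\in\mathcal{H}).$$
Let $L_A$ be the maximal accretive operator on $L^2(X;m)$ associated with
$$\cE_A(f,h)=\langle A\partial f,\partial h\rangle,\qquad f,h\in\cF.$$
A function $u\in\cF$ is \emph{$A$-harmonic} in $U$ if $\cE_A(u,v)=0$ for all $v\in\cF_U$, and \emph{harmonic} if this holds with $A=I$. The notion is local, so it extends to $\cF_{\mathrm{loc}}$.

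We now name the conditions that occur in our results. The conditions on the volume are
\begin{equation*}\label{VD}\tag*{VD}
V(x,2r)\lesssim V(x,r),
\end{equation*}
\begin{equation*}\label{V}\tag*{V($\alpha$)}
V(x,r)\asymp r^\alpha,
\end{equation*}
for all $x\in X$ and $r>0$. Given $\beta_1,\beta_2\ge2$, let $\Psi(r)=r^{\beta_1}$ for $r<1$ and $\Psi(r)=r^{\beta_2}$ for $r\ge1$. The condition \ref{HK} asks that the heat kernel of $(\cE,\cF)$ be bounded above and below by expressions of the form
\begin{equation*}\label{HK}\tag*{HK($\Psi$)}
\frac{C}{V(x,\Psi^{-1}(t))}\exp\left(-\sup_{s>0}\left(\frac{c\,d(x,y)}{s}-\frac{t}{\Psi(s)}\right)\right).
\end{equation*}

The space is \emph{annularly connected} if, for some $C_{AC}\ge2$ and all $x,r$,
\begin{equation*}\label{AC}\tag*{AC}
\begin{gathered}
\text{any two points of }B(x,2r)\setminus B(x,r)\text{ are joined}\\
\text{by a path in }B(x,C_{AC}r)\setminus B(x,r/C_{AC}).
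\end{gathered}
\end{equation*}
This is a quantitative absence of local cut points.

The space has a \emph{doubling harmonic function} if some non-constant real continuous $g\in\cF_{\mathrm{loc}}$ is harmonic in $X$ and satisfies
\begin{equation*}\label{DH}\tag*{DH}
\osc_{2B}g\lesssim\osc_Bg\quad\text{for every ball }B.
\end{equation*}

For a Radon measure $\nu$, let $|\nabla_\nu f|^2$ be the density of the part of $\Gamma(f)$ that is absolutely continuous with respect to $\nu$. The \emph{weighted Poincar\'e inequality} holds if there are a non-zero doubling measure $\nu$, an exponent $p\in(1,2)$ and $\sigma\ge2$ such that, for all $f\in\cF$ and all balls $B=B(x,r)$,
\begin{equation*}\label{WP}\tag*{WP($\Psi$)}
\left(\frac{1}{\Psi(r)\nu(B)}\int_B|f-f_B|^2\dd m\right)^{1/2}\lesssim\left(\frac{1}{\nu(B)}\int_{\sigma B}|\nabla_\nu f|^p\dd\nu\right)^{1/p}.
\end{equation*}
The point is that $p<2$. The measure $\nu$ may be singular with respect to $m$.

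For a ball $B$ of radius $r$, put
$$b_A(f,B)^2=\frac{1}{\Psi(r)}\inf\left\{\int_B|f-u|^2\dd m:u\in\cF\text{ is $A$-harmonic in }B\right\}.$$
The \emph{harmonic approximation estimate} holds if, for all $\lambda,\Lambda$, all $A\in\cA(\lambda,\Lambda)$ and all $f\in\cF$,
\begin{equation*}\label{HA}\tag*{HA($\Psi$)}
\int_0^\infty\int_Xb_A(f,B(x,r))^2\,\frac{m(\mathrm{d}x)}{V(x,r)}\frac{\mathrm{d}r}{r}\lesssim\cE(f).
\end{equation*}
Finally, the \emph{square root property} holds if, for all $\lambda,\Lambda$ and all $A\in\cA(\lambda,\Lambda)$,
\begin{equation*}\label{SR}\tag*{SR}
\mathrm{Dom}(L_A^{1/2})=\cF\quad\text{and}\quad\|L_A^{1/2}f\|_2^2\asymp\cE(f)\text{ for all }f\in\cF.
\end{equation*}

We can now state the theorem.

\begin{theorem}\label{thm_main}
Let $(X,d,m,\cE,\cF)$ be an unbounded MMD space satisfying \ref{V} and \ref{HK}, where $\Psi(r)=r^\beta$ and $\beta>\alpha$. Suppose that $X$ is homeomorphic to a subset of $\mathbb{R}^2$ and satisfies \ref{AC}. Then \ref{SR} holds, and so do \ref{DH}, \ref{WP} and \ref{HA}.
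\end{theorem}

The proof runs along the chain
$$\text{\ref{AC}}\Rightarrow\text{\ref{DH}}\Rightarrow\text{\ref{WP}}\Rightarrow\text{\ref{HA}}\Rightarrow\text{\ref{SR}}.$$
The first implication uses planarity and the resistance estimate of \cite{GY24}. The second uses strong recurrence but not planarity. The last two need only \ref{VD} and \ref{HK}, and we prove them for general $\Psi$ in view of Corollary \ref{cor_rough}.

\begin{remark}
Several steps have classical models. The resistance estimate is derived in \cite{GY24} from work of Kajino, Shimizu \cite{KS24} and Kigami \cite{Kig12}. The condition \ref{DH} is a counterpart of the absence of critical points for planar elliptic equations \cite{AN01}, and our use of the graph $K_{3,3}$ is in the spirit of the proofs of Tutte's embedding theorem \cite{Tut63}. The inequality \ref{WP} resembles the conclusion of the theorem of Keith, Zhong \cite{KZ08}. The estimate \ref{HA} is of the type found by Dorronsoro \cite{Dor85}; a version with harmonic functions of the Laplacian on metric measure spaces is studied by Hyde \cite{Hyd26}. In proving it, we use Carleson estimates as in \cite{AHLMT02}, corona decompositions as in \cite{DS93}, a dimension count as in \cite{Che99}, and a telescoping of Dirichlet problems as in \cite[Section 4]{GY24} and \cite{CJKS20}.
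\end{remark}

\begin{remark}
Planarity and \ref{AC} are used only to obtain \ref{DH}. We do not know whether \ref{SR} holds on Sierpi\'nski carpets in dimension three or more.
\end{remark}

We turn to the applications. The first concerns the carpets themselves.

\begin{corollary}\label{cor_carpet}
\ref{SR} holds on the unbounded Sierpi\'nski carpet, and on every unbounded generalized Sierpi\'nski carpet in $\mathbb{R}^2$.
\end{corollary}

The second concerns spaces that are fractal only at large scales. On these, $L_A=-\mathrm{div}(A\nabla)$ is an ordinary divergence form operator.

\begin{corollary}\label{cor_rough}
The estimate (\ref{eq_Kato}) holds for all complex bounded measurable accretive coefficients on each of the following spaces.
\begin{enumerate}[label=(\arabic*)]
\item The Sierpi\'nski carpet cable system.
\item The unbounded pre-Sierpi\'nski carpet in $\mathbb{R}^2$, with Neumann boundary conditions.
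\item Any complete Riemannian manifold with Ricci curvature bounded below and positive injectivity radius that is roughly isometric to the unbounded carpet.
\end{enumerate}
\end{corollary}

\begin{remark}
In cases (2) and (3), the results of \cite{BEH20} and \cite[Theorem 1.2]{AMR22} give the inhomogeneous estimate $\|(1+L_A)^{1/2}f\|_2\asymp\|\nabla f\|_2+\|f\|_2$. That estimate concerns scales below one, where these spaces are Euclidean. The homogeneous estimate involves the fractal scales as well.
\end{remark}

The third is of interest already for real symmetric coefficients.

\begin{corollary}\label{cor_Lip}
On any of the spaces in Theorem \ref{thm_main} and Corollary \ref{cor_rough}, we have
$$\|L_A^{1/2}f-L_{A'}^{1/2}f\|_2\lesssim\|A-A'\|\,\cE(f)^{1/2}\quad\text{for }A,A'\in\cA(\lambda,\Lambda),\ f\in\cF.$$
\end{corollary}

Section \ref{sec_hk} collects consequences of the heat kernel estimates. Sections \ref{sec_DH} and \ref{sec_WP} contain the proofs of ``\ref{AC}$\Rightarrow$\ref{DH}'' and ``\ref{DH}$\Rightarrow$\ref{WP}''. Section \ref{sec_cubes} treats Dirichlet problems on dyadic cubes, which are used for ``\ref{WP}$\Rightarrow$\ref{HA}'' in Section \ref{sec_HA}. Section \ref{sec_SR} proves ``\ref{HA}$\Rightarrow$\ref{SR}'' and Corollary \ref{cor_Lip}. The examples are in Section \ref{sec_eg}.

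\section{Consequences of heat kernel estimates}\label{sec_hk}

From here to the end of Section \ref{sec_SR}, we assume \ref{VD} and \ref{HK}, and $A\in\cA(\lambda,\Lambda)$.

\begin{proposition}[{\cite[Theorem 1.2]{GHL15}, \cite[Theorem 1.12]{AB15}}]\label{prop_HK}
For every ball $B=B(x,r)$ and every $f\in\cF$,
\begin{equation*}\label{PI}\tag*{PI($\Psi$)}
\int_B|f-f_B|^2\dd m\lesssim\Psi(r)\Gamma(f)(2B).
\end{equation*}
For every $s>0$ there is a cutoff function $\varphi\in\cF$, with $0\le\varphi\le1$, equal to $1$ on $B(x,r)$ and compactly supported in $B(x,r+s)$, such that for all $f\in\cF$, with $U=B(x,r+s)\setminus B(x,r)$,
\begin{equation*}\label{CS}\tag*{CS($\Psi$)}
\int_X|f|^2\dd\Gamma(\varphi)\lesssim\Gamma(f)(U)+\frac{1}{\Psi(s)}\int_U|f|^2\dd m.
\end{equation*}
\end{proposition}

In particular, the cutoff function for $B\subset2B$ has $\cE(\varphi)\lesssim m(B)/\Psi(r)$. We record three standard consequences.

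\begin{lemma}\label{lem_basic}
Let $B$ be a ball of radius $r$.
\begin{enumerate}[label=(\arabic*)]
\item If $f\in\cF_B$, then $\|f\|_2^2\lesssim\Psi(r)\cE(f)$.
\item If $u$ is $A$-harmonic in $B$ and $c\in\mathbb{C}$, then $\Gamma(u)(\frac34B)\lesssim\Psi(r)^{-1}\int_B|u-c|^2\dd m$.
\item Let $B_i$ be countably many balls, of radii $r_i$, such that each $2B_i$ meets boundedly many $2B_k$, all with $r_k\asymp r_i$. Then there are $\varphi_i\in\cF$, with $0\le\varphi_i\le1$ and compact support in $2B_i$, such that $\sum_i\varphi_i=1$ on $\bigcup_iB_i$ and
$$\cE(\varphi_if)\lesssim\Gamma(f)(2B_i)+\frac{1}{\Psi(r_i)}\int_{2B_i}|f|^2\dd m\quad\text{for }f\in\cF_{\mathrm{loc}}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $X$ is unbounded and geodesic, $m(3B\setminus B)\asymp m(3B)$. Apply \ref{PI} on $3B$.

(2) We may take $c=0$. Let $B=B(x,r)$ and $J(t)=\Gamma(u)(B(x,t))$. For $t+s\le r$, let $\varphi$ be the cutoff function for $B(x,t)\subset B(x,t+s)$. Testing with $\varphi^2u$ gives $\lambda\|\varphi\,\partial u\|\le2\Lambda\|u\,\partial\varphi\|$. By \ref{CS},
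$$J(t)\le C\big(J(t+s)-J(t)\big)+\frac{C}{\Psi(s)}\int_B|u|^2\dd m.$$
Thus $J(t)\le\frac{C}{C+1}J(t+s)+\Psi(s)^{-1}\int_B|u|^2\dd m$, and the iteration lemma \cite[Chapter V, Lemma 3.1]{Gia83} gives the claim.

(3) By the Leibniz rule and \ref{CS}, the estimate holds with $\varphi_i$ replaced by the cutoff function $\psi_i$ for $B_i\subset2B_i$. Put $\varphi_i=\psi_i\prod_{k<i}(1-\psi_k)$. Only boundedly many factors differ from $1$ on $2B_i$, and we apply the estimate to one factor at a time.
\end{proof}

The next proposition is what we take from \cite[Section 8]{GY24}.

\begin{proposition}\label{prop_GY}
Assume \ref{V} and $\Psi(r)=r^\beta$, with $\gamma:=\beta-\alpha>0$.
\begin{enumerate}[label=(\arabic*)]
\item Functions in $\cF_{\mathrm{loc}}$ are continuous. For real $f$ and every ball $B$ of radius $r$,
\begin{equation}\label{eq_Morrey}
(\osc_Bf)^2\lesssim r^\gamma\,\Gamma(f)(10B).
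\end{equation}
\item For distinct $a,b\in X$ there is $u\in\cF_e$, harmonic in $X\setminus\{a,b\}$, with $0\le u\le1$, $u(a)=0$ and $u(b)=1$. We call it the \emph{potential with poles $a,b$}.
\item For $z\in X$ and $s>0$ there is $e\in\cF_e$, harmonic in $B(z,s)\setminus\{z\}$, with $e(z)=0$ and $e=1$ off $B(z,s)$. In terms of the effective resistance $R_{\mathrm{eff}}$, for $y\in B(z,s)$,
\begin{equation}\label{eq_key}
0\le e(y)\le\frac{R_{\mathrm{eff}}(z,y)}{R_{\mathrm{eff}}(z,X\setminus B(z,s))}\lesssim\left(\frac{d(z,y)}{s}\right)^\gamma.
\end{equation}
\item If $u$ is harmonic in $2B$, then $|u(x)-u(y)|\lesssim(d(x,y)/r)^\gamma\sup_{2B}|u|$ for $x,y\in B$.
\end{enumerate}
\end{proposition}

Here (1) is given by the proof of \cite[Lemma 8.4]{GY24}, which involves only balls inside $10B$. Existence in (2) and (3) is \cite[Corollary 8.9]{GY24}. The bound (\ref{eq_key}) is the main step in the proof of \cite[Proposition 8.12]{GY24}, combined with Proposition 8.2 and Lemma 8.11 there. Part (4) is contained in \cite[Theorem 2.1]{GY24}.

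\section{Proof of \texorpdfstring{``\ref{AC}$\Rightarrow$\ref{DH}''}{AC implies DH}}\label{sec_DH}

We work under the hypotheses of Theorem \ref{thm_main}, and all functions are real. The plan is to spread smallness of a potential along three disjoint paths. By (\ref{eq_key}), a path can be blocked only where large values of both signs occur. By planarity, this cannot happen to all three paths at once.

\begin{lemma}\label{lem_comp}
Let $u\in\cF_e$, and let $W$ be a component of $\{u>t\}$ in which $u$ is bounded and harmonic. Then $W=X$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$ let $v=(u-t-\varepsilon)_+1_W$. Near each point, $v$ coincides with $(u-t-\varepsilon)_+$ or with $0$. So $v\in\cF_{\mathrm{loc}}$, and its support lies in $W$. Let $\varphi_r$ be the cutoff function for $B(o,r)\subset B(o,2r)$, so that $\cE(\varphi_r)\lesssim r^{-\gamma}$. Then
$$0=\cE(u,\varphi_rv)=\int_{W\cap\{u>t+\varepsilon\}}\varphi_r\dd\Gamma(u)+\int_Xv\dd\Gamma(u,\varphi_r).$$
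Letting $r\to\infty$ and then $\varepsilon\to0$ gives $\Gamma(u)(W)=0$. By (\ref{eq_Morrey}), $u$ is constant on $W$. Hence $W$ is closed as well as open.
\end{proof}

We use this in two ways. First, a function that is harmonic in a bounded open set $U$ attains its extrema over $\overline{U}$ on $\partial U$. Second, if $u$ is a potential with two poles, then all the sets $\{u>t\}$ and $\{u<t\}$ are connected. Connected open subsets of $X$ are path connected, since $X$ is geodesic.

The following lemma is where the resistance estimate enters.

\begin{lemma}\label{lem_alt}
There is $\kappa\in(0,1)$ with the following property. Let $u\in\cF_e$ be harmonic in $B(y,2s)$, let $T>0$, and suppose $|u(y)|\le T/2$. Then at least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $|u|\le T$ on $B(y,\kappa s)$.
\item For each sign, some path in $B(y,2s)\cap\{\pm u>-T\}$ joins $y$ to $\{\pm u>T\}$.
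\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (b) fails, say for the minus sign. Let $W$ be the component of $B(y,2s)\cap\{u<T\}$ that contains $y$. Then $|u|\le T$ on $W$, so it suffices to show $B(y,\kappa s)\subset W$. Otherwise, since balls are connected, there is $z\in\partial W\cap B(y,\kappa s)$.

Let $e$ be the function of Proposition \ref{prop_GY}(3) for $B(z,s)$. Both $u$ and $e$ are harmonic in $W\cap B(z,s)$. At each boundary point of this set, $u=T$ or $e=1$, and therefore $T-u\le2Te$. By the maximum principle and (\ref{eq_key}),
$$\frac T2\le T-u(y)\le2Te(y)\le CT\kappa^\gamma.$$
This is false for small $\kappa$.
\end{proof}

We need two facts from topology.
\begin{itemize}
\item The $n$-arc theorem for $n=3$, see \cite{Why48}. If a locally compact, connected, locally connected metric space cannot be disconnected by removing two points, then any two of its points are joined by three arcs that meet only at their endpoints.
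\item The van Kampen--Flores theorem, see \cite[Chapter 5]{Mat03}. For every continuous map from $K_{3,3}$ to $\mathbb{R}^2$, there are two edges without a common vertex whose images intersect.
\end{itemize}

\begin{lemma}\label{lem_triod}
There is $N\ge4$ with the following property. Whenever $d(x,p_j)=(j+1)r$ for $j=1,2,3$, there are $Nr$-Lipschitz paths $\pi_j:[0,2]\to B(x,Nr)$ from $x$ to $p_j$ such that
$$\pi_j([0,1])\subset B(x,r),\qquad d\big(\pi_j([1,2]),\pi_k([0,2])\big)\ge r/N\quad(j\ne k).$$
\end{lemma}

\begin{proof}
Suppose that for each $n$ the claim with $N=n$ fails for some $x^n,r_n,p_j^n$. The pointed spaces $(X,d/r_n,x^n)$ are uniformly doubling. Along a subsequence, they converge in the pointed Gromov--Hausdorff sense to a proper geodesic space $(Z,z)$, and $p_j^n\to z_j$. The points $z,z_1,z_2,z_3$ are distinct.

No finite set $S$ disconnects $Z$. Indeed, Hausdorff limits of the paths in \ref{AC} show that two points at distance $3s/2$ from $w\in Z$ lie in a continuum contained in $\{s/C_{AC}\le d(w,\cdot)\le C_{AC}s\}$. Given a geodesic between two points of $Z\setminus S$, we replace a short segment around each point of $S$ on it by such a continuum.

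Glue a closed disc to $Z$ by identifying three of its boundary points with $z_1,z_2,z_3$. No two points disconnect the new space, so three arcs, disjoint except for their endpoints, join $z$ to the center of the disc. Each contains exactly one $z_j$. Their initial parts are arcs $\widetilde\pi_j$ in $Z$ from $z$ to $z_j$ that meet only at $z$. Parametrize them by $[0,2]$ so that $\widetilde\pi_j([0,1])\subset B(z,1/2)$. Then $\widetilde\pi_j([1,2])$ has positive distance from the other two arcs.

Fix a sufficiently fine partition of $[0,2]$ containing $1$. In the $n$-th space, join approximations of the corresponding points of $\widetilde\pi_j$ by geodesics, starting at $x^n$ and ending at $p_j^n$. For large $n$ these paths have the required properties with a constant independent of $n$, a contradiction.
\end{proof}

\begin{proposition}\label{prop_doubling}
Let $u$ be the potential with poles $a,b$. If $a,b\notin B(x,2Nr)$, then
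$$\osc_{B(x,2r)}u\lesssim\osc_{B(x,r)}u.$$
\end{proposition}

\begin{proof}
Put $v=u-u(x)$ and $s=r/(4N)$. By the maximum principle, there are points $p_j$ with $d(x,p_j)=(j+1)r$ and $|v(p_j)|\ge\sup_{B(x,2r)}|v|$. Let $\pi_j$ be the paths of Lemma \ref{lem_triod}.

\emph{Claim.} Let $T>0$, $t_1,t_2,t_3\in[1,2]$ and $y_j=\pi_j(t_j)$. If $|v|\le T/2$ on $\pi_j([0,t_j])$ for all $j$, then $|v|\le T$ on $B(y_j,\kappa s)$ for some $j$.

If not, Lemma \ref{lem_alt}(b) holds at each $y_j$. The sets $U^\pm=\{\pm v>T\}$ are then non-empty, and they are path connected. Fix $q^\pm\in U^\pm$. We obtain paths $\pi_j^\pm$ from $y_j$ to $q^\pm$ with
$$\pi_j^\pm\subset\big(B(y_j,2s)\setminus U^\mp\big)\cup U^\pm.$$
Together with the paths $\pi_j|_{[0,t_j]}$, they define a map from $K_{3,3}$ to $X$, with vertex classes $\{x,q^+,q^-\}$ and $\{y_1,y_2,y_3\}$. Let $j\ne k$. The balls $B(y_j,2s)$ and $B(y_k,2s)$ are disjoint, so $\pi_j^+$ misses $\pi_k^-$. The path $\pi_j|_{[0,t_j]}$ avoids $B(y_k,2s)\cup U^+\cup U^-$, so it misses $\pi_k^\pm$. Thus edges without a common vertex have disjoint images. Since $X$ embeds in $\mathbb{R}^2$, this is impossible, and the claim follows.

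Let $T_0>\sup_{B(x,r)}|v|$, and start with $t_j=1$ and $T=2T_0$. The claim allows us to increase one $t_j$ by $\kappa/(8N^2)$, or up to $2$, at the cost of doubling $T$. After a bounded number of steps, some $t_j$ equals $2$. Hence $\sup_{B(x,2r)}|v|\le|v(p_j)|\lesssim T_0$.
\end{proof}

\begin{proof}[Proof of ``\ref{AC}$\Rightarrow$\ref{DH}'']
A potential $u$ with poles $a,b$ is not constant on any ball. Indeed, if $u$ is constant near $x\notin\{a,b\}$, then by Proposition \ref{prop_doubling} it is constant on $B(x,d(x,\{a,b\})/(2N))$. So the set of such $x$ is open and closed in $X\setminus\{a,b\}$. The latter set is dense, and it is connected by \ref{AC}. Since $u(a)\ne u(b)$, there is no such $x$.

Fix $o\in X$, let $u_n$ be potentials whose poles both tend to infinity, and put
$$g_n=\frac{u_n-u_n(o)}{\osc_{B(o,1)}u_n}.$$
On each ball, the $g_n$ with $n$ large are uniformly bounded by Proposition \ref{prop_doubling}, and equicontinuous by Proposition \ref{prop_GY}(4). A subsequence converges locally uniformly to a function $g$ with $\osc_{B(o,1)}g=1$. By Lemma \ref{lem_basic}(2), applied to differences, it converges locally in energy too. Hence $g\in\cF_{\mathrm{loc}}$ is harmonic in $X$, and Proposition \ref{prop_doubling} passes to the limit.
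\end{proof}

\section{Proof of \texorpdfstring{``\ref{DH}$\Rightarrow$\ref{WP}''}{DH implies WP}}\label{sec_WP}

We keep the assumptions of Proposition \ref{prop_GY}. Let $g$ be as in \ref{DH}, and put $\nu=\Gamma(g)$. By Lemma \ref{lem_basic}(2), (\ref{eq_Morrey}) and \ref{DH},
\begin{equation}\label{eq_nu}
\nu(B)\asymp r^{-\gamma}(\osc_Bg)^2
\end{equation}
for every ball $B$ of radius $r$. In particular, $\nu$ is doubling. It suffices to prove \ref{WP} for real $f\in\cF$. Fix such an $f$ and write
$$E(B)=r^{-\gamma}(\osc_Bf)^2.$$
Strong recurrence forces a typical thin level band of $f$ to break into small pieces. On one such piece we build a test function for $g$ out of $f$.

\begin{lemma}\label{lem_dich}
There are $\theta_0\in(0,1)$ and $C$, independent of $f$, such that every ball $B$ of radius $r$ satisfies at least one of the following.
\begin{enumerate}[label=(\alph*)]
\item $E(B)\nu(B)\le C\left(\int_{2B}|\nabla_\nu f|\dd\nu\right)^2$.
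\item There are balls $B_i$ with radii in $[\theta_0r,r]$ such that the $10B_i$ are disjoint subsets of $10B$ and $\sum_iE(B_i)\ge4E(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall fix $\theta\le1/10$ and then $\theta_0\le\theta$. Suppose that (b) fails and that $\omega=\osc_Bf>0$.

Let $\{x_i\}$ be a maximal $\theta r$-separated subset of $\overline{2B}$, and let $B_i=B(x_i,\theta r)$. The number of these balls is at most a constant $n_\theta$. They split into a bounded number of families, independent of $\theta$, in each of which the $10B_i$ are disjoint. Let $\varphi$ be the cutoff function for $B\subset2B$, and put $\omega_i=\osc_{B_i}f$ and $\rho_i=\osc_{B_i}\varphi$. By the failure of (b), and by (\ref{eq_Morrey}) with $\cE(\varphi)\lesssim r^{-\gamma}$,
$$\sum_i\omega_i^2\lesssim\theta^\gamma\omega^2,\qquad\sum_i\rho_i^2\lesssim\theta^\gamma.$$
Fix $\theta$ so small that these bounds give $\sum_i\rho_i\omega_i\le\omega/4$, and put $w=\omega/(8n_\theta)$.

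For $t\in\mathbb{R}$, let $I_t$ be the set of $i$ such that $B_i$ meets $\{|f-t|<w\}$. Then
$$\int_{\mathbb{R}}\sum_{i\in I_t}\rho_i\dd t\le\sum_i\rho_i(\omega_i+2w)\le\frac\omega2.$$
Since $f(B)$ is an interval of length $\omega$, there is $y\in B$ such that $\sum_{i\in I_t}\rho_i<1$ for $t=f(y)$. Let $W$ be the component of $\{|f-t|<w\}$ containing $y$. Then $W\subset2B$. Otherwise $\varphi$ would take every value in $[0,1]$ along a path in $W\cap\overline{2B}$, and this would force $\sum_{i\in I_t}\rho_i\ge1$.

Put $\psi=(1-2|f-t|/w)_+1_W$. As in Lemma \ref{lem_comp}, $\psi\in\cF_{\mathrm{loc}}$, and it has compact support. By the chain rule and the Cauchy--Schwarz inequality for energy measures,
$$|\Gamma(\psi,g)|\le\frac2w1_{2B}|\nabla_\nu f|\,\nu.$$
Let $B'=B(y,\theta_0r)$. Since (b) fails, $\osc_{B'}f\le2\theta_0^{\gamma/2}\omega$. Fix $\theta_0$ so small that this is at most $w/4$. Then $B'\subset W$ and $\psi\ge1/2$ on $B'$. Testing the harmonicity of $g$ with $\psi\cdot(g-g(y))$, we obtain
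$$\frac{\nu(B')}{2}\le\int_X\psi\dd\nu=-\int_X(g-g(y))\dd\Gamma(\psi,g)\le\frac{2\osc_{2B}g}{w}\int_{2B}|\nabla_\nu f|\dd\nu.$$
Now $\nu(B')\asymp\nu(B)$ and $w\asymp\omega$, while $\osc_{2B}g\asymp r^{\gamma/2}\nu(B)^{1/2}$ by (\ref{eq_nu}). This gives (a).
\end{proof}

\begin{proof}[Proof of ``\ref{DH}$\Rightarrow$\ref{WP}'']
For $p\in(1,2)$ put $E_p(B)=E(B)^{p/2}\nu(B)^{1-p/2}$. In case (a), H\"older's inequality gives
$$E_p(B)\le C\int_{10B}|\nabla_\nu f|^p\dd\nu.$$
In case (b), we have $\nu(B_i)\ge c\,\nu(B)$ with $c>0$ independent of $p$. Fix $p$ so close to $2$ that $4^{p/2}c^{1-p/2}\ge2$. Then
$$\sum_iE_p(B_i)\ge\Big(\sum_iE(B_i)\Big)^{p/2}\big(c\,\nu(B)\big)^{1-p/2}\ge2E_p(B).$$
Start from $B$, stop at every ball that satisfies (a), and replace every other ball by the balls in (b). In each generation, the tenfold dilates are disjoint subsets of $10B$. If $B'$ runs over the $n$-th generation, then
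$$E_p(B)\le C\sum_{k<n}2^{-k}\int_{10B}|\nabla_\nu f|^p\dd\nu+2^{-n}\sum_{B'}E_p(B').$$
By H\"older's inequality and (\ref{eq_Morrey}), $\sum_{B'}E_p(B')\lesssim\cE(f)^{p/2}\nu(10B)^{1-p/2}$. Letting $n\to\infty$, we get
$$\left(\frac{E(B)}{\nu(B)}\right)^{p/2}\lesssim\frac{1}{\nu(B)}\int_{10B}|\nabla_\nu f|^p\dd\nu.$$
Since $r^{-\beta}\int_B|f-f_B|^2\dd m\lesssim E(B)$, this gives \ref{WP} with $\sigma=10$.
\end{proof}

\section{Dirichlet problems on dyadic cubes}\label{sec_cubes}

In this section and the next we assume only \ref{VD}, \ref{HK} and \ref{WP}.

Let $\delta=1/(100\sigma)$. By \cite[Theorem 4.1]{HK12}, there are finitely many systems of dyadic cubes with the following properties. Each system is a nested sequence of Borel partitions of $X$, indexed by the generation $n\in\mathbb{Z}$. A cube $Q$ of generation $n$ has side $\ell_Q=\delta^n$ and a center $x_Q$, with
$$B(x_Q,\ell_Q/12)\subset Q\subset B(x_Q,4\ell_Q).$$
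Every ball of radius $r$ lies in a cube of one of the systems with diameter $\lesssim r$.

Let $\cD$ be the first system. The letters $Q,R,S$ denote its cubes, and $P$ denotes a cube of any system. Put $B_Q=B(x_Q,10\ell_Q)$, so that
\begin{equation}\label{eq_nest}
\sigma B_Q\subset\tfrac12B_R\quad\text{if }Q\subsetneq R.
\end{equation}
There is a fixed $n_0$ such that, for $Q$ of generation $n$, we can choose a cube $\widetilde Q\supset B_Q$ of generation $n-n_0$ in one of the systems. Define the Hilbert seminorms
$$\|f\|_Q^2=\frac{1}{\Psi(\ell_Q)}\inf_{c\in\mathbb{C}}\int_{B_Q}|f-c|^2\dd m,\qquad[f]_Q=\frac{\|f\|_Q}{\nu(Q)^{1/2}}.$$

First, we have two maximal inequalities. They are the only consequences of \ref{WP} that we need.

\begin{lemma}\label{lem_max}
\begin{enumerate}[label=(\arabic*)]
\item For $f\in\cF$, we have $\int_X\sup_{Q\ni x}[f]_Q^2\,\nu(\mathrm{d}x)\lesssim\cE(f)$. In particular, $\sum_Q\|f\|_Q^2\lesssim\cE(f)$ for every family of disjoint cubes.
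\item There are $q>2$ and $C_*$ such that, for $h$ harmonic in $B_R$ and every family of disjoint cubes $Q\subsetneq R$,
$$\sum_Q[h]_Q^q\,\nu(Q)\le C_*[h]_R^q\,\nu(R).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{M}$ be the Hardy--Littlewood maximal operator of $\nu$. By \ref{WP}, we have $[f]_Q^p\lesssim\mathcal{M}(1_{\sigma B_Q}|\nabla_\nu f|^p)$ on $Q$. So (1) follows from the boundedness of $\mathcal{M}$ on $L^{2/p}(\nu)$.

For (2), Lemma \ref{lem_basic}(2) and \ref{WP} give, for every ball $B$ with $2\sigma B\subset B_R$,
$$\left(\frac1{\nu(B)}\int_B|\nabla_\nu h|^2\dd\nu\right)^{1/2}\lesssim\left(\frac1{\nu(B)}\int_{2\sigma B}|\nabla_\nu h|^p\dd\nu\right)^{1/p}.$$
Gehring's lemma for doubling measures \cite[Theorem 3.3]{Zat05} improves such an inequality: for some $q>2$, the $L^q$ mean over a ball is bounded by a multiple of the $L^2$ mean over a fixed dilate. Covering $\frac12B_R$ by small balls and using Lemma \ref{lem_basic}(2) again, we get
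$$\left(\frac1{\nu(R)}\int_{\frac12B_R}|\nabla_\nu h|^q\dd\nu\right)^{1/q}\lesssim\left(\frac{\Gamma(h)(\frac34B_R)}{\nu(R)}\right)^{1/2}\lesssim[h]_R.$$
Now use (\ref{eq_nest}) and the boundedness of $\mathcal{M}$ on $L^{q/p}(\nu)$.
\end{proof}

Second, we telescope solutions of Dirichlet problems. For a cube $P$, let $\cF_P$ be the space $\cF_U$ for the interior $U$ of $P$. By Lemma \ref{lem_basic}(1) and the Lax--Milgram theorem, for $f\in\cF$ there is a unique $w_P\in\cF_P$ with $\cE_A(f-w_P,v)=0$ for all $v\in\cF_P$. Since $A$ commutes with $1_P$,
\begin{equation}\label{eq_wP}
\cE(w_P)\lesssim\Gamma(f)(P).
\end{equation}
Put $H_R^Af=f-w_{\widetilde R}$. This function is $A$-harmonic in $B_R$ and depends linearly on $f$.

For a family $\cR\subset\cD$ and $R\in\cR$, let $\ch(R)$ be the set of maximal members of $\cR$ strictly contained in $R$, and let $\ch^+(R)=\ch(R)\cup\{R\}$.

\begin{lemma}\label{lem_tele}
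If $A$ is self-adjoint, then for every finite $\cR\subset\cD$ and every $f\in\cF$,
$$\sum_{R\in\cR}\ \sum_{Q\in\ch^+(R)}\|f-H_R^Af\|_Q^2\lesssim\cE(f).$$
\end{lemma}

\begin{proof}
Put $d_P=w_P-\sum_{P'}w_{P'}$, where $P'$ runs over the dyadic children of $P$. The spaces $\cF_P$ of disjoint cubes are $\cE_A$-orthogonal. So $d_P$ is the projection of $f$ onto $\cF_P\ominus\bigoplus_{P'}\cF_{P'}$, and the $d_P$ of one system are mutually orthogonal. Thus $\sum_P\cE(d_P)\lesssim\cE(f)$, where the sum is over all systems.

By Lemma \ref{lem_basic}(1) and (\ref{eq_wP}), $\sum_P\|w_P\|_2^2\lesssim\Psi(\delta^k)\cE(f)$ for the cubes of generation $k$. Letting $k\to\infty$ shows that $w_{\widetilde R}=\sum_{P\subset\widetilde R}d_P$ in $L^2$, with $P$ in the system of $\widetilde R$. Let $W_n$ be the sum of $|d_P|$ over all cubes, of all systems, of generation at least $n-n_0$. By Lemma \ref{lem_basic}(1),
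$$\|W_n\|_2\lesssim\sum_{k\ge n-n_0}\Psi(\delta^k)^{1/2}s_k,\qquad\text{where }\sum_ks_k^2\lesssim\cE(f).$$
Hence, by Young's inequality,
\begin{equation}\label{eq_Wn}
\sum_n\frac{\|W_n\|_2^2}{\Psi(\delta^n)}\lesssim\cE(f).
\end{equation}

For $R\in\cR$, let $\mathcal{S}(R)$ consist of $R$ and of the cubes $S$ with $Q\subsetneq S\subset R$ for some $Q\in\ch(R)$. These families are disjoint, because $R$ is the smallest member of $\cR$ containing such an $S$. Let $\mathcal{P}(R)$ consist of the cubes $P\subset\widetilde R$, in the system of $\widetilde R$, that meet $B_S$ for some $S\in\mathcal{S}(R)$ with $\ell_P=\delta^{-n_0}\ell_S$. Each $P$ belongs to boundedly many $\mathcal{P}(R)$. By orthogonality, the functions $v_R=\sum_{P\in\mathcal{P}(R)}d_P$ satisfy
\begin{equation}\label{eq_vR}
\sum_{R\in\cR}\cE(v_R)\lesssim\cE(f).
\end{equation}

Let $Q\in\ch^+(R)$ have generation $n$. If $P\subset\widetilde R$ meets $B_Q$ and has generation less than $n-n_0$, then $P\in\mathcal{P}(R)$: take for $S$ the appropriate ancestor of $Q$ and use (\ref{eq_nest}). Therefore $|w_{\widetilde R}-v_R|\le W_n$ on $B_Q$, and
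$$\|f-H_R^Af\|_Q^2\le2\|v_R\|_Q^2+\frac{2}{\Psi(\delta^n)}\int_{B_Q}W_n^2\dd m.$$
We sum the first term by Lemma \ref{lem_max}(1) and (\ref{eq_vR}). We sum the second by (\ref{eq_Wn}), since each $Q$ occurs at most twice and the balls $B_Q$ of one generation have bounded overlap.
\end{proof}

Third, we remove the fine scales of a function. A \emph{tree} with top $R$ is a finite family $\cT\subset\cD$ of subcubes of $R$ that contains $R$ and, with each $Q$, all cubes between $Q$ and $R$. We call $f\in\cF$ \emph{normalized on $\cT$} if $[f]_Q\le1$ for all $Q\in\cT$.

\begin{lemma}\label{lem_smooth}
If $f$ is normalized on a tree $\cT$ with top $R$, then there is $F\in\cF$ such that
$$\cE(F)+\sum_{Q\in\cT}\|f-F\|_Q^2\lesssim\nu(R),\qquad\Gamma(F)(\widetilde Q)\lesssim\nu(Q)\quad(Q\in\cT).$$
\end{lemma}

\begin{proof}
The function $\tau(x)=\min_{Q\in\cT}(\ell_Q+d(x,x_Q))$ is $1$-Lipschitz and bounded away from zero, and $\tau\le6\ell_R$ on $\frac12B_R$. For $x\in\frac12B_R$, let $Q$ attain the minimum. Let $S$ be the smallest cube with $Q\subset S\subset R$ and $\ell_S\ge\tau(x)$, or $S=R$ if there is none. Then $\ell_S\asymp\tau(x)$ and $d(x,x_S)\le5\ell_S$, so $B(x,\tau(x)/2)\subset B_S$. Since $[f]_S\le1$,
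\begin{equation}\label{eq_tau}
\inf_c\int_{B(x,\tau(x)/2)}|f-c|^2\dd m\lesssim\Psi(\tau(x))\,\nu(B(x,\tau(x))).
\end{equation}
Cover $\frac12B_R$ by finitely many balls $B_i=B(x_i,r_i)$, with $x_i\in\frac12B_R$ and $r_i=\tau(x_i)/100$, such that the $\frac15B_i$ are disjoint. If $2B_k$ meets $2B_i$, then $r_k\asymp r_i$ and $2B_k\subset10B_i$. Take $\varphi_i$ from Lemma \ref{lem_basic}(3), and put $F=\sum_i(f_{B_i}-f_{B_R})\varphi_i$. We claim that
\begin{equation}\label{eq_Whit}
\int_{B_i}|f-f_{B_R}-F|^2\dd m\lesssim\Psi(r_i)\nu(B_i),\qquad\Gamma(F)(2B_i)\lesssim\nu(B_i).
\end{equation}
The first bound follows from (\ref{eq_tau}). If $2B_i\subset\frac12B_R$, then on $2B_i$ the function $F$ differs by a constant from $\sum_k(f_{B_k}-f_{B_i})\varphi_k$. So the second bound follows from (\ref{eq_tau}) and $\cE(\varphi_k)\lesssim m(B_k)/\Psi(r_k)$. If $2B_i\not\subset\frac12B_R$, then $r_i\asymp\ell_R$, because all the centers $x_Q$ lie in $B(x_R,4\ell_R)$. In that case the second bound follows from $[f]_R\le1$.

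Summing (\ref{eq_Whit}) gives $\cE(F)\lesssim\nu(R)$, and hence $\|f-F\|_R^2\lesssim\nu(R)$ by \ref{PI}. If $Q\in\cT$ and $2B_i$ meets $\widetilde Q$, then $r_i\lesssim\ell_Q$. This gives $\Gamma(F)(\widetilde Q)\lesssim\nu(Q)$, and also
$$\sum_{Q\in\cT\setminus\{R\}}\|f-F\|_Q^2\lesssim\sum_i\nu(B_i)\sum_{n:\,\delta^n\gtrsim r_i}\frac{\Psi(r_i)}{\Psi(\delta^n)}\lesssim\nu(R).\qedhere$$
\end{proof}

\section{Proof of \texorpdfstring{``\ref{WP}$\Rightarrow$\ref{HA}''}{WP implies HA}}\label{sec_HA}

Lemma \ref{lem_tele} relies on orthogonality, which is lost when $A$ is not self-adjoint. Analytic continuation in $A$ still gives approximation by $A$-harmonic functions to any fixed accuracy. We upgrade this to a square summable error by induction on the number of independent $A$-harmonic functions available on a tree.

Let $\cT$ be a tree, and let $\cR\subset\cT$ contain its top. For $R\in\cR$, let $\cT(R)$ be the set of $Q\in\cT$ for which $R$ is the smallest member of $\cR$ containing $Q$. These sets are trees, and they partition $\cT$.

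\begin{lemma}\label{lem_corona}
Let $f$ be normalized on a tree $\cT$ with top $R_0$, and let $\eta>0$. Then there are $\cR\subset\cT$ containing $R_0$ and, for $R\in\cR$, functions $u_R$ that are $A$-harmonic in $B_R$, such that
$$\sum_{R\in\cR}\nu(R)\le C_\eta\nu(R_0),\qquad[f-u_R]_Q\le\eta\quad\text{for }Q\in\cT(R)\setminus\{R\}.$$
\end{lemma}

\begin{proof}
Take $F$ from Lemma \ref{lem_smooth}, and put $u_R=H_R^AF$. Let $\cG_0=\{R_0\}$. Given $\cG_k$, let $\cG_{k+1}$ consist, for each $R\in\cG_k$, of the maximal cubes $Q\in\cT$ with $Q\subsetneq R$ and $[f-u_R]_Q>\eta$. The numbers $\mu_k=\sum_{Q\in\cG_k}\nu(Q)$ are non-increasing. We shall find $K$, depending only on $\eta$ and the fixed constants, such that $\mu_K\le\nu(R_0)/2$. This suffices: we put $\cG_0,\dots,\cG_{K-1}$ into $\cR$ and repeat the construction, with a new $F$, below each cube of $\cG_K$. The result follows with $C_\eta=2K$.

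Write $A=A_0+iA_1$ with $A_0,A_1$ self-adjoint, and put $A(z)=A_0+zA_1$. Consider the rectangle
$$\Omega=\{z:|\re z|<\lambda/(2\Lambda),\ 0<\mathrm{Im}\,z<2\}.$$
For $z\in\overline\Omega$ we have $A(z)\in\cA(\lambda/2,4\Lambda)$. Keep the cubes chosen above fixed, let $\ch$ refer to the family $\cG_0\cup\dots\cup\cG_K$, and define
$$\Theta(z)=\sum_{k<K}\ \sum_{R\in\cG_k}\ \sum_{Q\in\ch(R)}\|F-H_R^{A(z)}F\|_Q^2.$$
The solutions given by the Lax--Milgram theorem depend holomorphically on $z$ near $\overline\Omega$. So $\Theta$ is the squared norm of a holomorphic function with values in a Hilbert space, and $\log\Theta$ is subharmonic.

By Lemma \ref{lem_max}(1), (\ref{eq_wP}) and Lemma \ref{lem_smooth}, for all $z\in\overline\Omega$,
$$\Theta(z)\lesssim\sum_{k<K}\sum_{R\in\cG_k}\Gamma(F)(\widetilde R)\lesssim K\nu(R_0).$$
For real $z$, the operator $A(z)$ is self-adjoint, and Lemma \ref{lem_tele} gives $\Theta(z)\lesssim\cE(F)\lesssim\nu(R_0)$. Let $\vartheta>0$ be the harmonic measure of the bottom side of $\Omega$ seen from $i$. By the two constants theorem, $\Theta(i)\lesssim K^{1-\vartheta}\nu(R_0)$. Since $A(i)=A$, the stopping rule yields
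$$\eta^2K\mu_K\le\eta^2\sum_{k=1}^K\mu_k\le2\Theta(i)+2\sum_{Q\in\cT}\|f-F\|_Q^2\lesssim K^{1-\vartheta}\nu(R_0).$$
It remains to take $K$ large.
\end{proof}

With $q$ and $C_*$ from Lemma \ref{lem_max}(2), fix $M\ge1$ such that
\begin{equation}\label{eq_M}
4^qC_*M^{2-q}\le\tfrac14.
\end{equation}
A tree $\cT$ with top $R$ is a \emph{$j$-tree} if there are $u_1,\dots,u_j\in\cF$, $A$-harmonic in $B_R$, such that for all $Q\in\cT$ and $i\le j$,
\begin{equation}\label{eq_jtree}
[u_i]_Q\le M+1,\qquad[u_i-v]_Q\ge\tfrac14\quad\text{for all }v\in\mathrm{span}(u_1,\dots,u_{i-1}).
\end{equation}
Every tree is a $0$-tree. It is essential that the constants in (\ref{eq_jtree}) do not depend on $j$.

\begin{lemma}\label{lem_dim}
There is $j_0$ such that every $j_0$-tree consists of its top alone.
\end{lemma}

\begin{proof}
Suppose that a $j$-tree contains a dyadic child $Q$ of its top $R$. By Lemma \ref{lem_basic}(2) and (\ref{eq_nest}), $\Gamma(u_i)(2B_Q)\lesssim M^2\nu(Q)$. Cover $B_Q$ by balls of radius $\varepsilon\ell_Q$ whose doubles have bounded overlap, and take a partition of $B_Q$ subordinate to this cover. By \ref{PI}, each $u_i$ is within $C\varepsilon M$ of a step function on this partition, in the seminorm $[\cdot]_Q$. Choose $\varepsilon$ with $C\varepsilon M\le1/16$. We obtain $j$ vectors of norm at most $M+2$, at mutual distances at least $1/8$, in a Hilbert space of bounded dimension. So $j$ is bounded.
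\end{proof}

Write $b(f,Q)=b_A(f,B_Q)$. Since constants are $A$-harmonic, $b(f,Q)\le\|f\|_Q$.

\begin{proposition}\label{prop_Carl}
For $0\le j\le j_0$ there is $C_j$ such that, if $f$ is normalized on a $j$-tree $\cT$ with top $R_0$, then
$$\sum_{Q\in\cT}b(f,Q)^2\le C_j\nu(R_0).$$
\end{proposition}

\begin{proof}
For $j=j_0$ this follows from Lemma \ref{lem_dim}. Assume it for $j+1$, and let $\cT$ be a $j$-tree. For $Q\in\cT$, choose $f^Q=f-\sum_ic_i^Qu_i$ with the smallest possible value of $a_Q:=[f^Q]_Q$. Then $a_Q\le1$ and $[\sum_ic_i^Qu_i]_Q\le2$. By (\ref{eq_jtree}) and downward induction on $i$, the coefficients $c_i^Q$ are bounded in terms of $j$ and $M$.

We build $\cR\subset\cT$ from $R_0$ downwards. For $R\in\cR$, let $\ch(R)$ consist of the maximal cubes $Q\in\cT$, $Q\subsetneq R$, such that
\begin{equation}\label{eq_stop}
a_Q<\tfrac12a_R\quad\text{or}\quad[f^R]_Q>Ma_R.
\end{equation}
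The proposition follows from the two estimates
\begin{align}
\sum_{Q\in\cT(R)}b(f,Q)^2&\lesssim(1+C_{j+1})\,a_R^2\,\nu(R)\quad(R\in\cR),\label{eq_step1}\\
\sum_{R\in\cR}a_R^2\,\nu(R)&\lesssim\nu(R_0).\label{eq_step2}
\end{align}

\emph{Proof of (\ref{eq_step1}).} For $Q\in\cT(R)$ we have $b(f,Q)=b(f^R,Q)$, because the $u_i$ are $A$-harmonic. If $a_R=0$, these numbers vanish. Otherwise put $\phi=f^R/(Ma_R)$. By (\ref{eq_stop}), $\phi$ is normalized on the tree $\cT'=\cT(R)$, and
$$[M\phi-v]_Q\ge\tfrac12\quad\text{for }Q\in\cT',\ v\in\mathrm{span}(u_1,\dots,u_j).$$
Apply Lemma \ref{lem_corona} to $\phi$ and $\cT'$ with $\eta=1/(4M)$. We get a family $\cR'$ and functions $u_S$ for $S\in\cR'$. The set $\cT'(S)\setminus\{S\}$ is a disjoint union of trees whose tops are dyadic children of $S$. Each of them is a $(j+1)$-tree, with $u_{j+1}=Mu_S$. By the induction hypothesis and $b(\phi,S)^2\le\nu(S)$,
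$$\sum_{Q\in\cT'}b(\phi,Q)^2\le(1+C_{j+1})\sum_{S\in\cR'}\nu(S)\lesssim(1+C_{j+1})\nu(R).$$

\emph{Proof of (\ref{eq_step2}).} Apply Lemma \ref{lem_smooth} on $\cT$ to $f$ and, after scaling, to each $u_i$. Call the resulting functions $F$ and $U_i$. Put
$$h_R=H_R^I\Big(F-\sum_ic_i^RU_i\Big),\qquad e_R=\sum_{Q\in\ch^+(R)}\|f^R-h_R\|_Q^2.$$
The function $h_R$ is harmonic in $B_R$. The coefficients $c_i^R$ are bounded. So Lemma \ref{lem_smooth}, and Lemma \ref{lem_tele} for the identity applied to each of $F,U_1,\dots,U_j$, give
\begin{equation}\label{eq_eR}
\sum_{R\in\cR}e_R\lesssim\nu(R_0).
\end{equation}
We claim that
\begin{equation}\label{eq_contr}
\sum_{Q\in\ch(R)}a_Q^2\nu(Q)\le\tfrac12a_R^2\nu(R)+Ce_R.
\end{equation}
The cubes with $a_Q<a_R/2$ contribute at most $\frac14a_R^2\nu(R)$. Since $a_Q\le[f^R]_Q$, the cubes with $[h_R]_Q\le\frac12[f^R]_Q$ contribute at most $4e_R$. By (\ref{eq_stop}), the remaining cubes satisfy
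$$a_Q\le2[h_R]_Q\quad\text{and}\quad[h_R]_Q>\tfrac12Ma_R.$$
If $e_R\ge a_R^2\nu(R)$, then $\|h_R\|_R^2\le4e_R$. By Lemma \ref{lem_max}(2) and H\"older's inequality, the remaining cubes then contribute at most $Ce_R$. If $e_R<a_R^2\nu(R)$, then $[h_R]_R\le2a_R$. By Lemma \ref{lem_max}(2) and (\ref{eq_M}), they then contribute at most
$$4\left(\tfrac12Ma_R\right)^{2-q}C_*(2a_R)^q\nu(R)\le\tfrac14a_R^2\nu(R).$$
This proves (\ref{eq_contr}). Sum it over the finite family $\cR$, absorb the first term on the right, and use (\ref{eq_eR}) and $a_{R_0}\le1$. This gives (\ref{eq_step2}).
\end{proof}

\begin{proof}[Proof of ``\ref{WP}$\Rightarrow$\ref{HA}'']
Let $f\in\cF$, and consider only the cubes of generations $n_1\le n\le n_2$. Put all cubes of generation $n_1$ into a family $\cR$. With each $R\in\cR$, include also the maximal $Q\subsetneq R$ with $[f]_Q>2[f]_R$. This splits the cubes into trees with tops $R\in\cR$, on which $[f]_Q\le2[f]_R$. The numbers $[f]_R$ at least double along any nested sequence in $\cR$. Hence Proposition \ref{prop_Carl} with $j=0$ and Lemma \ref{lem_max}(1) give
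$$\sum_Qb(f,Q)^2\lesssim\sum_{R\in\cR}[f]_R^2\,\nu(R)\le\frac43\int_X\sup_{Q\ni x}[f]_Q^2\,\nu(\mathrm{d}x)\lesssim\cE(f).$$
Let $n_1\to-\infty$ and $n_2\to+\infty$. For $x\in Q$ and $\delta\ell_Q<r\le\ell_Q$ we have $B(x,r)\subset B_Q$, so $b_A(f,B(x,r))\lesssim b(f,Q)$. Also $V(x,r)\asymp m(Q)$. Thus \ref{HA} holds.
\end{proof}

\section{Proof of \texorpdfstring{``\ref{HA}$\Rightarrow$\ref{SR}''}{HA implies SR}}\label{sec_SR}

We glue the local $A$-harmonic approximations of $f$ at one scale and test against the adjoint resolvent. Write $L=L_A$, so that $L^*=L_{A^*}$.

\begin{lemma}\label{lem_res}
For $f\in\cF$, $r>0$ and $t=\Psi(r)$,
$$t\,\|L(1+tL)^{-1}f\|_2^2\lesssim\int_Xb_A(f,B(x,11r))^2\,\frac{m(\mathrm{d}x)}{V(x,11r)}.$$
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $r$-separated set, let $B_i=B(x_i,r)$, and take $\varphi_i$ from Lemma \ref{lem_basic}(3). By integration over the disjoint balls $\frac12B_i$, the right-hand side dominates $\sum_ib_A(f,10B_i)^2$. So it suffices to bound the left-hand side by a multiple of
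$$\Sigma=\frac1t\sum_i\int_{10B_i}|f-u_i|^2\dd m,$$
whenever $u_i\in\cF$ is $A$-harmonic in $10B_i$ and $\Sigma<\infty$.

By Lemma \ref{lem_basic}(2) and \ref{PI}, $\sum_i\Gamma(u_i)(2B_i)\lesssim\Sigma+\cE(f)$. Hence the series $v=\sum_i\varphi_i(f-u_i)$ converges in $\cF$, and $\|v\|_2^2\lesssim t\Sigma$. Put $F=f-v$. On $2B_i$ we have $F-u_i=\sum_k\varphi_k(u_k-u_i)$. If $2B_k$ meets $2B_i$, then $u_k-u_i$ is $A$-harmonic in $4B_k\subset10B_i$. So Lemma \ref{lem_basic}(2) and (3) give
$$\sum_i\Gamma(F-u_i)(2B_i)\lesssim\Sigma.$$

Let $\|h\|_2=1$ and $\psi=(1+tL^*)^{-1}h$. Then $\|\psi\|_2\le1$, $\|L^*\psi\|_2\le2/t$ and $\cE(\psi)\lesssim1/t$. Hence $\sum_i\cE(\varphi_i\psi)\lesssim1/t$. Since $\cE_A(u_i,\varphi_i\psi)=0$,
$$(L(1+tL)^{-1}f,h)=\cE_A(f,\psi)=(v,L^*\psi)+\sum_i\cE_A(F-u_i,\varphi_i\psi).$$
Both terms on the right are bounded in modulus by $C(\Sigma/t)^{1/2}$.
\end{proof}

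\begin{proof}[Proof of ``\ref{HA}$\Rightarrow$\ref{SR}'']
The rest is the usual operator theory. The operator $L$ is maximal accretive. It is injective, by \ref{PI} and $m(X)=\infty$. By McIntosh's theorem \cite{McI86},
$$\|h\|_2^2\asymp\int_0^\infty\|(tL)^{1/2}(1+tL)^{-1}h\|_2^2\,\frac{\mathrm{d}t}{t}\quad\text{for }h\in L^2(X;m).$$
Take $h=L^{1/2}f$ with $f\in\mathrm{Dom}(L)$. Since $\mathrm{d}t/t\asymp\mathrm{d}r/r$ for $t=\Psi(r)$, Lemma \ref{lem_res} and \ref{HA} give $\|L^{1/2}f\|_2^2\lesssim\cE(f)$. As $\mathrm{Dom}(L)$ is dense in $\cF$, we get $\cF\subset\mathrm{Dom}(L^{1/2})$ with the same bound. The same holds for $L^*$. Therefore, for $f\in\mathrm{Dom}(L)$,
$$\lambda\cE(f)\le|(Lf,f)|=|(L^{1/2}f,(L^*)^{1/2}f)|\lesssim\|L^{1/2}f\|_2\,\cE(f)^{1/2}.$$
Since $\mathrm{Dom}(L)$ is a core for $L^{1/2}$, this gives the reverse inclusion and the reverse inequality.
\end{proof}

Theorem \ref{thm_main} is now proved.

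\begin{proof}[Proof of Corollary \ref{cor_Lip}]
We use only \ref{SR}, and may assume $0<\|A-A'\|<\lambda/4$. For $|z|<\lambda/(2\|A-A'\|)$, let $L_z$ have coefficients $A+z(A'-A)\in\cA(\lambda/2,2\Lambda)$. The functions
$$z\mapsto\frac1\pi\int_\varepsilon^{1/\varepsilon}L_z(1+tL_z)^{-1}f\,\frac{\mathrm{d}t}{\sqrt t}$$
are holomorphic. By the bounded functional calculus of $L_z$, they converge to $L_z^{1/2}f$ as $\varepsilon\to0$, and their norms are at most $C\|L_z^{1/2}f\|_2\lesssim\cE(f)^{1/2}$. So $z\mapsto L_z^{1/2}f$ is holomorphic and bounded, and the Schwarz lemma applies.
\end{proof}

\section{Examples related to the Sierpi\'nski carpet}\label{sec_eg}

Firstly, let $K\subset[0,1]^2$ be a generalized Sierpi\'nski carpet in the sense of \cite{BB99,BBKT10}, other than the full square, with length scale $l\ge3$. The standard carpet has $l=3$. We equip $K^\infty=\bigcup_{n\ge0}l^nK$ with its geodesic metric, which is comparable to the Euclidean one.

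\begin{proof}[Proof of Corollary \ref{cor_carpet}]
By \cite{BB92,BB99}, the conditions \ref{V} and \ref{HK} hold with $\Psi(r)=r^\beta$ and $\alpha<2\le\beta$. It remains to check \ref{AC}.

Let $y,y'\in B(x,2r)\setminus B(x,r)$. Tile $K^\infty$ by cells of side $s\asymp r$ and of diameter less than $r/2$. By the non-diagonality axiom, two cells that touch only at a corner share a side with a common third cell. So $y$ and $y'$ are linked by a chain of cells in $B(x,4r)$ in which consecutive cells share a side.

For $c\in\{0,l^{-2},l^{-1}\}$, let $G_c$ be the union, over the cells of the chain, of the four segments that cross the cell parallel to a side at distance $cs$ from that side. These segments lie in $K^\infty$, because the border squares are retained at every step of the construction. The set $G_c$ is path connected and meets each cell of the chain.

Parallel lines belonging to different values of $c$ are at least $s/l^2$ apart. So each of the two coordinates of $x$ is closer than $s/(2l^2)$ to the lines of at most one $G_c$. Hence some $G_c$ has distance at least $s/(2l^2)$ from $x$. Join $y$ and $y'$ to this $G_c$ inside their own cells.
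\end{proof}

Secondly, we pass to spaces that look like a fractal only from far away. These need not be planar or annularly connected. What we transfer to them is \ref{WP}. A rough isometry is a map that changes distances by at most a multiplicative and an additive constant, and whose image is within bounded distance of every point.

\begin{lemma}\label{lem_rough}
Let $X$ be as in Theorem \ref{thm_main}. Let $Y$ be an unbounded MMD space roughly isometric to $X$. Suppose that its measure $m'$ is doubling with $m'(B(y,1))\asymp1$, and that its energy measures have the form $|\nabla f|^2m'$. Suppose also that there are $p<2$ and $\sigma'\ge1$ such that, for each $r_0$ and all balls $B\subset Y$ of radius $r\le r_0$,
\begin{equation}\label{eq_locP}
\left(\frac1{m'(B)}\int_B|f-f_B|^2\dd m'\right)^{1/2}\le C_{r_0}\,r\left(\frac1{m'(B)}\int_{\sigma'B}|\nabla f|^p\dd m'\right)^{1/p}.
\end{equation}
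Then $Y$ satisfies \ref{WP} with $\beta_1=2$ and $\beta_2=\beta$.
\end{lemma}

\begin{proof}
Let $\nu$ be the measure in \ref{WP} on $X$. Both that inequality and (\ref{eq_locP}) persist when $p$ increases, so we may use one exponent $p<2$, as close to $2$ as we wish.

Let $\{x_i\}$ be a maximal $1$-separated subset of $X$, let $B_i=B(x_i,1)$, and take $\varphi_i$ from Lemma \ref{lem_basic}(3). Let $y_i\in Y$ be the image of $x_i$. Fix $s\ge1$ such that the balls $D_i=B(y_i,s)$ cover $Y$. Any fixed dilates of these balls have bounded overlap. Put
$$\nu'=\sum_i\nu(B_i)1_{D_i}m'.$$
The density of $\nu'$ is comparable to $\nu(B_i)$ on any fixed dilate of $D_i$, and $\nu'(B(y_k,r))\asymp\nu(B(x_k,r))$ for $r\ge1$. So $\nu'$ is doubling, and for $r\le1$ the inequality \ref{WP} reduces to (\ref{eq_locP}).

It remains to treat $B=B(y_k,r)$ with $r\ge1$. Put $F=\sum_if_{D_i}\varphi_i$ on $X$. Let $G_i^p=\int_{CD_i}|\nabla f|^p\dd m'$, with $C$ large. By (\ref{eq_locP}),
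$$\int_{D_i}|f-f_{D_i}|^2\dd m'+\int_{B_i}|F-f_{D_i}|^2\dd m+\Gamma(F)(B_i)\lesssim G_i^2.$$
In what follows, sums run over the $i$ with $d(x_i,x_k)\lesssim r$. We have
\begin{equation}\label{eq_transfer}
\int_B|f-f_B|^2\dd m'\lesssim\sum_iG_i^2+\inf_c\int_{B(x_k,Cr)}|F-c|^2\dd m.
\end{equation}
By H\"older's inequality, $\int_{B_i}|\nabla_\nu F|^p\dd\nu\lesssim G_i^p\nu(B_i)^{1-p/2}$. We use this and \ref{WP} on $X$ for the last term of (\ref{eq_transfer}). For the other term we use $(\sum_iG_i^2)^{p/2}\le\sum_iG_i^p$ and
$$\left(\frac{\nu'(B)}{\nu(B_i)}\right)^{1-p/2}\lesssim r^{\beta p/2},$$
which follows from doubling when $p$ is close to $2$. Altogether,
$$\left(\frac{1}{r^\beta\nu'(B)}\int_B|f-f_B|^2\dd m'\right)^{p/2}\lesssim\frac{1}{\nu'(B)}\sum_iG_i^p\nu(B_i)^{1-p/2}\lesssim\frac{1}{\nu'(B)}\int_{C'B}|\nabla_{\nu'}f|^p\dd\nu'.\qedhere$$
\end{proof}

The carpet cable system is described in \cite[Section 9]{GY24}. The pre-Sierpi\'nski carpet is the union of the unit squares spanned by the unit cells of $K^\infty$. It carries its geodesic metric, Lebesgue measure and the Neumann form $\int|\nabla f|^2\dd x$.

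\begin{proof}[Proof of Corollary \ref{cor_rough}]
Each of the three spaces is roughly isometric to $K^\infty$ and satisfies \ref{VD}, with unit balls of measure comparable to one. Each satisfies \ref{HK} with $\beta_1=2$ and $\beta_2=\beta$. For the pre-carpet this is proved in \cite{BB99}, and for the other two it follows from stability under rough isometries \cite{BBK06}. The inequality (\ref{eq_locP}) is the local Sobolev--Poincar\'e inequality, which holds with $p=\max\{1,2n/(n+2)\}$ in local dimension $n$. By Lemma \ref{lem_rough}, \ref{WP} holds. Sections \ref{sec_HA} and \ref{sec_SR} then give \ref{SR}.
\end{proof}

\end{document}
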